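\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Dyad}{\mathrm{Dyad}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}

\title{A PTAS for preemptive weighted flow time\\ on a constant number of machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of scheduling jobs with release times, processing times, and weights preemptively so that the total weighted flow time is minimized. For one machine, Rohwedder and Wiese (STOC 2021) gave a $(2+\epsilon)$-approximation algorithm, and Armbruster, Rohwedder, and Wiese (STOC 2023) improved it to a PTAS. For two or more machines, approximation schemes were known only with quasi-polynomial running time, and it was open whether any constant ratio can be achieved in polynomial time.

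We present a PTAS for every constant number of machines when jobs may migrate. The machines may have different speeds, and we need no assumption on the size of the input numbers. Our algorithm is a dynamic program that cuts the time axis at points that depend on the solution. We show that in some near-optimal schedule, the jobs that are passed across such a cut can be described with logarithmically many bits. We also prove that migration is necessary: without it, there is no polynomial time constant factor approximation for two identical machines, unless $\mathrm{FPT}=\mathrm{W}[1]$.
\end{abstract}

\section{Introduction}

In the weighted flow time problem, a set $J$ of $n$ jobs arrives over time. Job $j$ has a release time $r_j\ge0$, a processing time (or size) $p_j>0$, and a weight $w_j>0$, all rational. If $j$ completes at time $C_j$, then its flow time is $C_j-r_j$, and we want to minimize $\sum_jw_j(C_j-r_j)$. We have $m$ uniformly related machines with speeds $\sigma_1\ge\dots\ge\sigma_m>0$. A job may be preempted and resumed later, also on another machine (migration), but it never runs on two machines at once.

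The approximability of the case $m=1$ was determined in a sequence of papers. Chekuri and Khanna~\cite{CK02} gave a quasi-polynomial time approximation scheme (QPTAS) for quasi-polynomially bounded inputs. Batra, Garg, and Kumar~\cite{BGK18} obtained a constant ratio in pseudo-polynomial time, and Feige, Kulkarni, and Li~\cite{FKL19} made the running time polynomial. Rohwedder and Wiese~\cite{RW21} lowered the ratio to $2+\epsilon$ via a geometric covering problem. Finally, Armbruster, Rohwedder, and Wiese~\cite{ARW23} solved this covering problem exactly, which gives a PTAS. The problem is strongly NP-hard~\cite{LLLR84}.

Much less is known for a constant number $m\ge2$ of machines. For quasi-polynomially bounded inputs there is a QPTAS without migration due to Bansal~\cite{Ban05}, and one with or without migration due to Armbruster, Rohwedder, and Wiese~\cite{ARW24}. The latter authors name two machines, or constantly many, as the natural next question after their PTAS, and they point out that no polynomial time $O(1)$-approximation is known there.

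The polynomial time algorithms above rely on the following fact. On one machine, deadlines can be met if and only if no time interval is overloaded by the jobs that must run inside it. This fails for two machines of speed $1$. If three jobs of sizes $1,1,2$ are released at time $0$ and have deadlines $1,1,2$, then no interval is overloaded, but there is no feasible schedule. The reason is that finishing some jobs early can force a machine to be idle later.

\subsection{Our contribution}

We extend the results of~\cite{RW21,ARW23} from one machine to any constant number of machines.

\begin{thm}\label{thm:main}
For every fixed $m\in\N$ and $\epsilon>0$ there is a deterministic polynomial time $(1+\epsilon)$-approximation algorithm for weighted flow time on $m$ uniformly related machines with preemption and migration.
\end{thm}

The running time is $n^{2^{O(m^2/\epsilon)}}$ times a polynomial in the input length. The QPTAS in~\cite{ARW24} does not need migration, so one might hope to remove this assumption from Theorem~\ref{thm:main}. We show that this is unlikely to be possible.

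\begin{thm}\label{thm:hard}
Unless $\mathrm{FPT}=\mathrm{W}[1]$, there is no polynomial time $O(1)$-approximation algorithm for preemptive weighted flow time on two identical machines without migration.
\end{thm}

Our algorithm is a dynamic program (DP) whose subproblems are time intervals. The difficulty is that many jobs can be released in an interval and finish long after it, and we cannot afford to list them in the description of a subproblem. We would like these jobs to be simply the largest jobs of their respective weights, since then it suffices to know roughly how many there are of each weight. For each such job we prove a dichotomy. Either it can trade places with the largest competing job of its weight, or we can delay $O(m^2)$ jobs of this weight and thereby create a moment at which only $O(m)$ urgent jobs are unfinished. At such a moment the DP can cut the time axis. We cut there, which separates the job from the competitors that it cannot trade places with.

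A second difficulty is caused by jobs with short flow times that happen to cross a cut. Their deadlines can lie on $\Theta(\log n)$ different scales. We move the cut to the left until all but $O(m^2)$ of them are unstarted, and we hand the unstarted ones to the next subproblem as a set with a short description. A potential function shows that all modifications together cost only a factor $1+\epsilon$.

We use several ideas from earlier work. The grid with two random offsets is taken from~\cite{RW21}. Describing sets of jobs by rounded budgets with $O_\epsilon(\log n)$ bits is in the spirit of~\cite{BGK18,RW21}, and summarizing other jobs by the machine capacity that they occupy is in the spirit of the QPTAS in~\cite{ARW24}. Our reduction to bounded input numbers follows the plan of~\cite{FKL19}, but needs a different argument for several machines. We leave open whether there is a PTAS for constantly many unrelated machines with migration, and whether the exponent of our running time can be made independent of~$\epsilon$.

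\subsection{Other related work}

For arbitrary nondecreasing cost functions on one machine, Bansal and Pruhs~\cite{BP14} gave an $O(\log\log P)$-approximation, where $P$ is the ratio of the largest to the smallest size. Armbruster, Rohwedder, and Wiese~\cite{ARW25} achieved the ratio $2+\epsilon$ in quasi-polynomial time for quasi-polynomially bounded sizes. Moseley~\cite{Mos19} and Bansal and Batra~\cite{BB21} studied such cost functions on identical machines with migration, and the latter obtained a constant ratio when all jobs are released together. For unweighted flow time on any number of identical machines, Leonardi and Raz~\cite{LR07} proved a logarithmic ratio.

\section{Reduction to bounded instances}\label{sec:reduction}

We assume that $1/\epsilon\in\N$ and $n\ge2$, and we aim at the ratio $1+O(\epsilon)$. For nonnegative vectors $y,v$ we write $y\preceq v$ if for every $k$ the $k$ largest entries of $y$ sum to at most the $k$ largest entries of $v$, where vectors are padded with zeros. This relation is transitive, and it is preserved if we append the same entries to both vectors. Let $\sigma:=(\sigma_1,\dots,\sigma_m)$ and $f(k):=\sigma_1+\dots+\sigma_{\min\{k,m\}}$.

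Instead of a schedule we compute a deadline $d_j>r_j$ for each job. We call $[r_j,d_j)$ the \emph{window} of $j$ and write $F_j:=d_j-r_j$. The \emph{cost} of the deadlines is $\sum_jw_jF_j$, and they are \emph{feasible} if some schedule meets them. For $S\subseteq J$ let $p(S):=\sum_{j\in S}p_j$ and
\[
\capa(S):=\int f\bigl(|\{j\in S:r_j\le t<d_j\}|\bigr)\,dt .
\]
For $\tau\in\Z$ we call $[\tau,\tau+1)$ the \emph{slot} $\tau$. Feasibility is a maximum flow problem, which yields the following.

\begin{thm}[\cite{Mar82,FG86}]\label{thm:flow}
Deadlines are feasible if and only if $p(S)\le\capa(S)$ for all $S\subseteq J$, and then a schedule can be computed in polynomial time. If all speeds, sizes, release times, and deadlines are integers, then they are feasible if and only if each job $j$ can be given amounts $x_j(\tau)\ge0$ in the slots of its window, summing to $p_j$, such that $(x_j(\tau))_j\preceq\sigma$ in every slot. These amounts can be chosen integral.
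\end{thm}

Let $T:=\max_jr_j+p(J)$. An instance with at most $n$ jobs is \emph{bounded} if its speeds, sizes, and release times are integers of value $n^{O_\epsilon(1)}$, and its weights lie between $1$ and $n^{O_\epsilon(1)}$ and take only $W=O_\epsilon(\log n)$ different values. All constants hidden here are polynomial in $1/\epsilon$. For a bounded instance let $\OPT$ be the minimum cost of feasible integer deadlines that are at most $T$.

\begin{lem}\label{lem:reduction}
Suppose that for bounded instances we can compute in polynomial time feasible integer deadlines that are at most $T$ and cost $(1+O(\epsilon))\OPT$. Then Theorem~\ref{thm:main} holds.
\end{lem}

For the rest of this section we normalize $\sigma_1=1$. We first show that a tiny overload can be repaired. Let $N:=4n/\epsilon$ and $\eta:=N^{-2-2/\epsilon}$. Deadlines are \emph{almost feasible} if $p(S)\le\capa(S)+\eta\max_{j\in S}F_j$ for all nonempty $S\subseteq J$.

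\begin{lem}\label{lem:repair}
Given almost feasible deadlines, we can compute in polynomial time feasible deadlines whose cost is larger by a factor of at most $1+13\epsilon$.
\end{lem}

\begin{proof}
A \emph{scale} is a number $\lambda=N^{2k}$ with $k\in\Z$. A job is small for $\lambda$ if $F_j<\lambda/N$, large if $F_j\ge\lambda N$, and medium otherwise. Each job is medium for exactly one scale. Hence we can choose a residue of $k$ modulo $1/\epsilon$ such that the jobs that are medium for a scale with this residue contribute at most an $\epsilon$-fraction of the cost. For each job we mark the largest scale with this residue for which the job is large.

Consider a marked scale $\lambda$. Give the interval $[i\lambda/N,(i+1)\lambda/N)$ the color $i\bmod N$. The windows of the small jobs meet at most $2n\le N/2$ colors, and the window of a medium job $j$ meets at most $3F_jN/\lambda$ colors. So some color is met by no small job, and by medium jobs of total weight at most $6\sum_{j\text{ medium}}w_jF_j/\lambda$. Every job whose window meets this color requests an extension of $2\lambda$. We increase each deadline by the largest request of its job. The requests of medium jobs increase the cost by at most a $12\epsilon$-fraction, and a large job requests at most $2F_j/N\le\epsilon F_j$.

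Let $S\ne\emptyset$, let $F:=\max_{j\in S}F_j$, and let $\lambda$ be the scale marked for a job that attains $F$. Then $\lambda/N\ge\eta F$, and this job meets the color chosen for $\lambda$. Take the last interval of this color that meets an old window of a job in $S$. The next interval of this color meets no such old window, but it is contained in an extended one. Thus $\capa(S)$ grows by at least $\lambda/N$, and Theorem~\ref{thm:flow} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Let $\kappa:=4n/\eta$ and $J_k:=\{j:\kappa^k\le p_j<\kappa^{k+1}\}$. For an offset $o\in\{0,\dots,1/\epsilon-1\}$, the $i$-th \emph{band} is the union of the sets $J_k$ with $o+i/\epsilon\le k\le o+(i+1)/\epsilon$. Only the sets $J_k$ with $k\equiv o\pmod{1/\epsilon}$ lie in two bands. So for some offset the optimal costs of the bands sum to at most $1+\epsilon$ times the optimal cost for $J$. We try all offsets.

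Consider a nonempty band and let $u$ be its smallest size divided by $\kappa$. We round release times down to multiples of $u$, sizes down to multiples of $u/\kappa$, and speeds up to multiples of $1/\kappa$. This preserves the feasibility of deadlines. We also require deadlines to be multiples of $u$. Every flow time is at least $\kappa u$, so the optimum grows by a factor of at most $1+2/\kappa$. With time unit $u$ and work unit $u/\kappa$, all data except the weights are integers, and sizes and speeds are at most $\kappa^{3+1/\epsilon}$. By standard steps (Appendix~\ref{app:bounded}) this instance reduces to bounded instances, and we apply the assumed algorithm.

Let $d_j$ be the maximum of $r_j+p_j$ and the at most two deadlines computed for $j$. Each computed window is at least as long as the rounded size of its job, so the cost is at most $1+O(\epsilon)$ times the optimum. By Lemma~\ref{lem:repair} it remains to show that these deadlines are almost feasible.

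Let $S\ne\emptyset$ and $F:=\max_{j\in S}F_j\ge\max_{j\in S}p_j$, and suppose that the largest job of $S$ is in $J_k$. The set $S':=S\cap(J_{k-1}\cup J_k)$ lies in one band, for which $u\le F/\kappa$, and $p(S\setminus S')\le nF/\kappa$. For the rounded data of this band we have $p(S')\le\capa(S')$. Undoing the rounding of the sizes, the release times, and the speeds changes $p(S')-\capa(S')$ by at most $nF/\kappa$ each. Hence $p(S)\le\capa(S)+4nF/\kappa=\capa(S)+\eta F$.
\end{proof}

\section{Computing an approximate solution}\label{sec:dp}

From now on the instance is bounded. Let $K=2^{\Theta(m^2/\epsilon)}$ be a sufficiently large power of two, and let $\Gamma$ be a sufficiently large constant multiple of $mK^2$. We index the jobs in the order of their release times and write $J[s,t)$ for the set of jobs released in $[s,t)$. A job is \emph{larger} than another one if it has a larger size, where ties are broken by index.

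\paragraph{Sets of jobs.}
A \emph{budget vector} $\beta$ has an entry $\beta_w=k_w\nu$ for each of the $W$ weights $w$. Here the $k_w$ are nonnegative integers with sum at most $2W$, and $\nu$ is a power of two in $[1/W,\,2nT\max_jw_j]$. There are $n^{O_\epsilon(1)}$ budget vectors. For every nonnegative vector $v$ with $\|v\|_1=0$ or $1\le\|v\|_1\le nT\max_jw_j$ there is a budget vector $\beta$ with
\begin{equation}\label{eq:budget}
\beta\ge v\qquad\text{and}\qquad\|\beta\|_1\le3\|v\|_1 .
\end{equation}
Indeed, for $v\ne0$ take $\nu\in[\|v\|_1/W,\,2\|v\|_1/W)$ and round each entry up to a multiple of $\nu$.

For $U\subseteq J$ and a nonnegative vector $\beta$, let $\Top(U,\beta)$ contain, for each weight $w$, the $\lfloor\beta_w/w\rfloor$ largest jobs of weight $w$ in $U$ (or all of them, if there are fewer). We also need a version that treats the time scales before a point $b$ separately. For a power of two $L$ let
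\[
\Dyad(b,L,y,\beta):=\bigcup_{a=1,2,4,\dots,L}\Top\Bigl(J\bigl[b-a,\min\{b-a/2,y\}\bigr),\ \beta/\sqrt a\Bigr).
\]
A \emph{basic set} is a set of jobs with consecutive indices, a set $\Top(J[x,y),\beta)$, or a set $\Dyad(b,L,y,\beta)$, where $x,y,b,L\in\{0,\dots,T\}$ and $\beta$ is a budget vector. Let $\Y$ contain all sets obtained from basic sets by at most $\Gamma$ unions, intersections, and differences. Let $\X$ contain all sets obtained in the same way from the sets $Y$ and $\Top(Y,\beta)$ with $Y\in\Y$ and budget vectors $\beta$. Both families can be listed in polynomial time.

\paragraph{Subproblems.}
A \emph{reservation} is a dummy job of weight zero with a prescribed window and size. It stands for work on jobs that are paid for elsewhere. Reservations of size zero are always discarded. An \emph{outlet} allows a subproblem to leave some work unfinished.

\begin{defn}\label{def:subproblem}
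A \emph{subproblem} $\Pi=(s,t,X,R,O)$ consists of integers $0\le s<t\le T$, a set $X\in\X$ of jobs released before $t$, a multiset $R$ of at most $\Gamma$ reservations with windows in $[s,t)$, and a multiset $O$ of at most $\Gamma$ outlets. An outlet is a pair $(d,v)$ with $t<d\le T$ and a vector $v$ of $m$ sizes. All times and sizes are nonnegative integers of value at most $f(m)T$. We call the elements of $X$ and $R$ \emph{items}.

A \emph{solution} gives each $j\in X$ an integer deadline $d_j>\max\{r_j,s\}$, and thereby the window $I_j:=[\max\{r_j,s\},\min\{d_j,t\})$. It gives each item $e$ an amount of \emph{work} $x_e(\tau)\ge0$ in each slot of its window such that
\begin{enumerate}
\item $(x_e(\tau))_e\preceq\sigma$ in every slot $\tau$,
\item the work of each reservation, and of each job with $d_j\le t$, sums to its size, and
\item each job with $d_j>t$ receives at most its size and is assigned to an outlet $(d,v)$ with $d=d_j$, and for each outlet $(d,v)$ the missing amounts of its jobs form a vector $y\preceq v$.
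\end{enumerate}
Its cost is $\sum_{j\in X}w_j(d_j-r_j)$. It is \emph{integral} if all $x_e(\tau)$ are integers.
\end{defn}

An item \emph{arrives} at the left end of its window. By Theorem~\ref{thm:flow}, the solutions to $\Pi_0:=(0,T,J,\emptyset,\emptyset)$ correspond to the feasible integer deadlines that are at most $T$.

\paragraph{Rules.}
A subproblem is \emph{terminal} if $t=s+1$, $X=\emptyset$, and the sizes of its reservations form a vector $y\preceq\sigma$. We reduce subproblems with the following rules, each of which may be used whenever its results are subproblems in the sense of Definition~\ref{def:subproblem}. Only the first rule has a charge.
\begin{description}
\item[Fix.] Remove a job $j$ from $X$ and let $r:=\max\{r_j,s\}$. Either choose $d\in(r,t]$ and add a reservation of size $p_j$ with window $[r,d)$. Or choose $q\in\{0,\dots,p_j\}$, replace an outlet $(d,v)$ by an outlet $(d,v')$ with $(v',q)\preceq v$, and add a reservation of size $p_j-q$ with window $[r,t)$. In both cases the charge is $w_j(d-r_j)$.
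\item[Split.] Replace a reservation with window $[r,d)$ by two reservations of the same total size with windows $[r,c)$ and $[c,d)$.
\item[Merge.] Replace some reservations with a common window, whose sizes form the vector $y$, by reservations with this window and sizes $v_1,\dots,v_m$, where $y\preceq v$.
\item[Cut.] Choose $c\in(s,t)$, a partition $X=X_1\cup X_2$, a partition $R=R_1\cup R_2$, and outlets $O_1$ with deadlines in $(c,t]$. Continue with $(s,c,X_1,R_1,O_1)$ and $(c,t,X_2,R_2\cup R',O)$. Here $R'$ contains, for each $(d,v)\in O_1$, reservations of sizes $v_1,\dots,v_m$ with window $[c,d)$.
\end{description}
Let $\val(\Pi)$ be the minimum total charge with which $\Pi$ can be reduced to terminal subproblems.

\begin{lem}\label{lem:dp}
In time $n^{2^{O(m^2/\epsilon)}}$ we can compute $\val(\Pi)$ for all $\Pi$ and, if it is finite, the deadlines of a solution to $\Pi$ of cost $\val(\Pi)$.
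\end{lem}

\begin{proof}
We first check for each rule that solutions to its results yield a solution to $\Pi$ whose cost is their total cost plus the charge. This is clear for Split. For Fix, the job takes over the work of its reservation, and $y\preceq v'$ implies $(y,q)\preceq v$. For Merge and Cut we use that $y\preceq v$ holds if and only if $y=Bv$ for a nonnegative matrix $B$ whose row and column sums are at most $1$~\cite[Chapter~2]{MOA11}. Suppose that the reservations of sizes $v$ have the work vector $x(\tau)$ in slot $\tau$. We replace it by $Bx(\tau)\preceq x(\tau)$. This provides the amounts $y$ within the same window. For Merge we give them to the original reservations, and for Cut to the jobs assigned to the outlet.

The numbers of subproblems and of rule applications are $n^{2^{O(m^2/\epsilon)}}$. Cut shortens the interval, and the other rules keep it. We therefore treat the intervals by increasing length. For each subproblem we first compute the best value obtained by stopping or by applying Cut. The other three rules are then handled by a shortest path computation. With each value we store the deadlines chosen by Fix.
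\end{proof}

The main work is to show that these rules can produce a near-optimal solution. We prove this in Sections~\ref{sec:structured} and~\ref{sec:decompose}.

\begin{lem}\label{lem:key}
It holds that $\val(\Pi_0)\le(1+O(\epsilon))\OPT$.
\end{lem}

Lemmas~\ref{lem:reduction}, \ref{lem:dp}, and~\ref{lem:key} together prove Theorem~\ref{thm:main}.

\section{Structured subproblems}\label{sec:structured}

The constructions in this and the next section belong to the analysis only. We start with an optimal solution and apply rules to it, modifying it from time to time. Our first lemma says that the rules can follow a given solution without any loss.

\begin{lem}\label{lem:follow}
Consider a subproblem with an integral solution. Subject to the restrictions given by $\X$ and $\Gamma$, each of the following steps can be carried out such that the results have integral solutions, their total cost plus the charge equals the old cost, and all items not involved keep their work.
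\begin{enumerate}
\item Fix any job. Its reservation inherits its window and its work.
\item Split any reservation at any integer time, or merge all reservations with a given window.
\item Cut at $c$, provided that no reservation has $c$ in the interior of its window, the jobs in $X_1$ arrive before $c$ and have deadlines at most $t$, and the jobs in $X_2$ have no work before $c$. We may partition the jobs in $X_1$ with $d_j>c$ into groups with equal deadlines and use one outlet per group. A group with a single job yields at most one reservation, which inherits the work of this job from time $c$ on.
\end{enumerate}
\end{lem}

\begin{proof}
We claim that if $(y,z)\preceq v$ for integer vectors $y,z$ and $v\in\N_0^m$, then there is a nonincreasing $v'\in\N_0^m$ with $y\preceq v'$ and $(v',z)\preceq v$. Let $g(k)$ and $\zeta(k)$ be the sums of the $k$ largest entries of $v$ and $z$, and let $h(k):=\min_{i\ge0}(g(k+i)-\zeta(i))$. The function $h$ is concave, nondecreasing, constant for $k\ge m$, and $h(0)=0$. So $v'_k:=h(k)-h(k-1)$ has the claimed properties.

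For Fix we apply the claim to the outlet of the job, if it has one. For Merge, and for a group in Cut, we apply it in each slot of the new window with $v=\sigma$, where $y$ is the work of the group and $z$ is the other work. The $k$-th new reservation gets the work $v'_k$ in this slot. All vectors $v'$ are nonincreasing, so $y\preceq v'$ remains true after summing over the slots. The other statements are immediate.
\end{proof}

\paragraph{Hierarchical grid.}
Choose $L_0\in\{1,2,4,\dots,K/2\}$ and let $L_i:=L_0K^i$. Let $\ell_{\max}$ be minimal with $K^{\ell_{\max}}\ge T$. Choose an integer $z\in[0,L_{\ell_{\max}})$ and let $G_i:=z+L_i\Z$. A \emph{cell} of $G_i$ is an interval $[g,g+L_i)$ with $g\in G_i$.

A window $I=[r,d)$ is \emph{$\ell$-aligned} if $d\in G_i$ for all $i<\ell$ with $L_i\le|I|$. This property is preserved if $r$ increases. To \emph{align} a window, we take the largest $i<\ell$ with $L_i\le2|I|$, if there is one, and round $d$ up to $G_i$. The new length is at most $3|I|$, and it is less than $L_{i+1}$ if $i+1<\ell$. So the new window is $\ell$-aligned.

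Let $\varphi_\ell(I):=\sqrt{|I|\cdot L_i}$ for the largest $i<\ell$ such that the interior of $I$ contains a point of $G_i$, and $\varphi_\ell(I):=0$ if there is no such $i$. This value is monotone in $I$ and in $\ell$.

We now describe the subproblems that we maintain. Let $M:=2m+1$ and $Q:=m(m+1)$.

\begin{defn}\label{def:structured}
A subproblem $\Pi=(s,t,X,R,O)$, together with an integral solution and a set $E$ of \emph{excluded} jobs, is \emph{structured of level $\ell$} if the following holds.
\begin{enumerate}
\item\label{s:length} We have $t-s\le3L_\ell$ and $|O|\le M+2$.
\item\label{s:aligned} The window of each item is $\ell$-aligned or ends at $t$.
\item\label{s:res} Each reservation is of one of three kinds. \emph{Regular} ones have a window $[s,d)$ with $d\in G_\ell\cup\{t\}$, and there are at most $m$ for each $d$. \emph{Loose} ones have another window $[s,d)$, and there are at most $M+m+Q$ of them. \emph{Late} ones have a window $[r,t)$ with $r>s$, and there are at most $Q$ of them.
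\item\label{s:sets} There is a set $Y\in\Y$ of jobs released before $s$ such that $X$ and $E$ partition $Y\cup J[s,t)$. Moreover, $E\cap Y=\Top(Y,\beta)$ for a budget vector $\beta$, and $E\setminus Y=J[s,t)\cap(B_1\cup B_2)$ for basic sets $B_1,B_2$.
\item\label{s:top} Let $i<\ell$ and let $C$ be a cell of $G_i$ that ends strictly before $t$. Among the jobs of any one weight that are released in $C\cap[s,t)$, each job in $E$ is larger than each job in $X$.
\end{enumerate}
We write $\cost(\Pi)$ for the cost of the solution, and we define the \emph{potential}
\[
\Phi(\Pi):=\sum_{j\in X}w_j\varphi_\ell(I_j)+\sum_{j\in E}w_j\min\bigl\{L_\ell/K,\ t-\max\{r_j,s\}\bigr\}.
\]
\end{defn}

We say also of an excluded job $j$ that it arrives at time $\max\{r_j,s\}$. The next lemma is proved in Section~\ref{sec:decompose}.

\begin{lem}\label{lem:decompose}
There is a number $A=O(m^2)$, independent of $K$, such that every structured subproblem $\Pi$ of level $\ell\ge1$ can be reduced by the rules to structured subproblems $\Pi_1,\dots,\Pi_k$ of level $\ell-1$ with
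\[
\text{total charge}+\sum_i\bigl(\cost(\Pi_i)+A\,\Phi(\Pi_i)\bigr)\le\cost(\Pi)+A\,\Phi(\Pi).
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
In a structured subproblem of level $0$ there are only $O(K^2)$ possible windows. We fix its jobs in the order of their indices and split all reservations into slots, merging after each step. Then we cut the interval into slots. By Lemma~\ref{lem:follow} this shows $\val(\Pi)\le\cost(\Pi)$. Induction with Lemma~\ref{lem:decompose} now gives $\val(\Pi)\le\cost(\Pi)+A\Phi(\Pi)$ on all levels.

Choose $L_0$ and then $z$ uniformly at random. Take an integral optimal solution to $\Pi_0$ and align all windows for $\ell=\ell_{\max}$, stopping at $T$ if a deadline would pass it. Then $\Pi_0$ is structured of level $\ell_{\max}$ with $Y=E=\emptyset$. Consider a job whose window had length $F$, and let
\[
h:=F\sum_{i\ge0}\min\bigl\{\sqrt{L_i/F},\sqrt{F/L_i}\bigr\}.
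\]
Aligning adds at most $3h$ to the length. If $L_i>F$, then the new window has a point of $G_i$ in its interior only if the old one had, which has probability at most $F/L_i$ over $z$. So the expectation of $\varphi_{\ell_{\max}}(I_j)$ over $z$ is at most $\sqrt3h$. Each power of two is one of the $L_i$ with probability at most $1/\log_2K$, and hence $\mathbb E[h]=O(F/\log K)$. Thus for some grid we have
\[
\val(\Pi_0)\le\cost(\Pi_0)+A\Phi(\Pi_0)\le\bigl(1+O(m^2/\log K)\bigr)\OPT=(1+O(\epsilon))\OPT.\qedhere
\]
\end{proof}

\section{Decomposing a structured subproblem}\label{sec:decompose}

In this section we prove Lemma~\ref{lem:decompose}. All constants hidden in the $O$-notation are absolute. Let $L:=L_{\ell-1}$ and $G:=G_{\ell-1}$. The \emph{boundaries} of $\Pi=(s,t,X,R,O)$ are the points $b\in G$ with $s+L<b\le t-L$. We perform one \emph{round} for each boundary, from left to right. A round modifies the solution to the current subproblem and then cuts off some structured subproblems of level $\ell-1$ on the left. We always merge regular reservations with equal windows.

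From now on $(s,t,X,R,O)$, $Y$, and $E$ refer to the current subproblem. Before the round for $b$ we maintain that
\begin{equation}\label{eq:start}
b-2L\le s<b-L
\end{equation}
and that Definition~\ref{def:structured} holds for level $\ell$, except that regular and loose reservations are defined with $G$ in place of $G_\ell$. This is true before the first round. After the last round, or if there is no boundary, we have $t-s\le3L$. Then the current subproblem is structured of level $\ell-1$, and it becomes $\Pi_k$.

Consider the round for $b$. We partition the jobs of $X\cup E$ that arrive before $b$ into \emph{atoms}, namely
\[
Y,\qquad J[s,b-L),\qquad\text{and}\qquad J[b-a,b-a/2)\quad\text{for }a=1,2,4,\dots,L.
\]
We set $a_j:=L$ for the jobs in the first two atoms and $a_j:=a$ for the others. So $j$ arrives in $[b-2a_j,b-a_j/2)$, and within an atom the distances of the arrivals from $b$ differ by a factor of at most $2$. By properties~\ref{s:sets} and~\ref{s:top}, each excluded job is larger than all jobs in $X$ of the same weight and atom.

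A job in $X$ is \emph{far} if it arrives before $b$ and $d_j>b$. The other jobs in $X$ that arrive before $b$ are \emph{active}, and so are the loose reservations. The window of a loose reservation is shorter than $L$ by property~\ref{s:aligned}. Hence the windows of all active items lie in $[s,b)$. We will turn some jobs into \emph{helpers}. A helper has deadline $b$ and is not active.

An item is \emph{pending} in slot $\tau$ if it arrives by time $\tau$ and has work in later slots. The amount of this later work is its \emph{load} in $\tau$. A slot in $[s,b)$ is \emph{thin} if at most $M$ active items are pending in it. For example, slot $b-1$ is thin. During the modifications below no item becomes active and no load of an active item increases, so thin slots stay thin.

\subsection{Moving work between items}

Consider one slot and omit it from the notation. We say that an item \emph{can take} an amount from another item if moving this amount of work preserves $(x_e)_e\preceq\sigma$. An item is \emph{saturated} if it lies in a set $S$ with $|S|<m$ and $x(S)=f(|S|)$.

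\begin{lem}\label{lem:slot}
In each slot of an integral solution the following holds.
\begin{enumerate}
\item At most $m$ items are saturated. Any other item can take a unit from every item with positive work.
\item An item $h$ can take any amount up to $x_e-x_h$ from an item $e$.
\item If $h\notin V$ cannot take a unit from any item in $V$, then $x(V)\le m\,x_h$.
\end{enumerate}
\end{lem}

\begin{proof}
If $x(S)=f(k)$ and $|S|=k<m$, then each item in $S$ has work at least $f(k)-f(k-1)=\sigma_k$. Suppose that $m+1$ items are saturated, and take such a set $S$ for the one with the least work. Then the total work is at least $f(k)+(m+1-k)\sigma_k>f(m)$, which is impossible. An unsaturated item can take a unit because of integrality and because the total work does not change. In the second statement, the new vector is a convex combination of the old one and a permutation of it.

For the third statement assume $x(V)>0$. Then $h$ lies in a set $S$ as above, and $x_e\le x_h$ for all $e\in V$. Hence $x(V)\le(k-1)x_h+(m-k)\sigma_k\le m\,x_h$.
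\end{proof}

Let $Z$ be a set of active items, let $h\notin Z$ be an item whose window ends at $b$ or later, and let $u$ be a slot. To \emph{postpone $h$ past $u$ via $Z$} means to change the work of $h$ and $Z$, obtaining an integral solution again, such that one unit of $h$ moves from a slot $\tau\le u$ to a slot in $(u,b)$, the total work in each slot stays the same, and no load of an item in $Z$ increases. The total load of $Z$ then drops by exactly one in slot $u$, by at most one in every slot, and not at all in the slots before $h$ arrives.

\begin{lem}\label{lem:blocked}
Suppose that $h$ has work in a slot $\tau_0\le u$ and cannot be postponed past $u$ via $Z$. Then there is a slot $\tau\in[\tau_0,u]$ with the following property. Let $V$ be the set of items in $Z$ that are pending and unsaturated in $\tau$. Then $V$ has no work in the slots $\tau+1,\dots,u$, and in no slot after $u$ can $h$ take a unit from an item in $V$.
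\end{lem}

\begin{proof}
Draw an arc from a slot to a later slot if some item in $Z$ is pending and unsaturated in the former and has work in the latter. Let $\tau$ be the last slot up to $u$ that is reachable from $\tau_0$. This gives the first claim. If the second claim fails, then there is a path $\tau_0<\dots<\tau_k$ with $\tau_{k-1}=\tau$ and $\tau_k>u$, whose arcs come from items $e_1,\dots,e_k$, such that $h$ can take a unit from $e_k$ in $\tau_k$. Move one unit of each $e_i$ from $\tau_i$ to $\tau_{i-1}$, and one unit of $h$ from $\tau_0$ to $\tau_k$. In each slot at most one unit changes its owner, which is allowed by Lemma~\ref{lem:slot} and the choice of $\tau_k$. So we have postponed $h$, a contradiction.
\end{proof}

\begin{lem}\label{lem:few}
Suppose that in each of the slots $c,\dots,u$ more than $m$ items of $Z$ are pending. Among the items outside $Z$ whose windows end at $b$ or later, at most $Q$ have work in these slots and cannot be postponed past $u$ via $Z$.
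\end{lem}

\begin{proof}
Among the items of $Z$ that are pending in $u$, let $e_1,\dots,e_{m+1}$ be those that arrive first. For each $e_i$ choose a slot $u_i>u$ in which it has work. Let $h$ be an item as in the statement and take $\tau$ and $V$ from Lemma~\ref{lem:blocked}. The set $V$ is nonempty, and its items are pending in $u$. If $V$ contained no $e_i$, then all $e_i$ would arrive by time $\tau$. They would all be pending in $\tau$, and one of them would be unsaturated and hence in $V$. So $V$ contains some $e_i$, and therefore $h$ is saturated in $u_i$. At most $m(m+1)=Q$ items are saturated in one of the slots $u_i$.
\end{proof}

\subsection{Describing the far jobs}

The following lemma is the dichotomy mentioned in the introduction.

\begin{lem}\label{lem:far}
Let $j$ be a far job. We can create at most $(m+1)(m+2)+1$ helpers, and pass the deadline of $j$ to a job $j^*$ that is $j$ itself or was active, such that the following holds. All these jobs have the same weight and atom as $j$, and $j$ is one of the helpers if $j^*\ne j$. If $e$ is an active job of this weight and atom that is larger than $j^*$, then there is a thin slot $\tau$ such that $e$ arrives by time $\tau$ and $j^*$ arrives after time $\tau$.
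\end{lem}

\begin{proof}
Call the active jobs of the same weight and atom that are larger than $j$ \emph{candidates}. The \emph{backlog} of a slot is the total load of the active items in it, not counting the $m+1$ largest loads. Let $j$ arrive at time $r$. Let $u$ be the last slot in $[s,r)$ with backlog less than $(m+1)p_j$, and $u:=s-1$ if there is none. Let $j^*$ be the largest job among $j$ and the candidates that arrive after time $u$.

\emph{Step 1: exchanging $j$ and $j^*$.} Suppose that $j^*\ne j$. For the moment make $j^*$ a helper, and let $Z$ be the set of the remaining active items. As long as $j^*$ has less than $p_j$ work in $[r,b)$, we postpone it past $r-1$ via $Z$. Suppose that this is impossible at some point. Since $p_{j^*}\ge p_j$, the job $j^*$ has work before time $r$, and Lemma~\ref{lem:blocked} yields a slot $\tau$ with $u<\tau<r$ and a set $V$. Initially the backlog of $\tau$ was at least $(m+1)p_j$, and we have postponed fewer than $p_j$ times. The set $V$ omits only $j^*$ and at most $m$ saturated items, so its load in $\tau$ exceeds $mp_j$. All of this work lies in $[r,b)$. By Lemma~\ref{lem:slot}, the job $j^*$ has more than $p_j$ work there, a contradiction.

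Let $p_j-q$ be the work of $j$ before time $b$. Now
\[
\sum_{r\le\tau<b}\max\{0,\,x_{j^*}(\tau)-x_j(\tau)\}\ge q,
\]
so by Lemma~\ref{lem:slot} the job $j$ can take $q$ units from $j^*$ in $[r,b)$. We let it do so, and $j$ becomes a helper. In return $j^*$ gets the deadline of $j$, all work of $j$ from time $b$ on, and its place in an outlet if it has one. Thus $j^*$ is far. No load in slot $u$ has changed.

\emph{Step 2: creating a thin slot.} All candidates larger than $j^*$ arrive by time $u$. If at most $(m+1)(m+2)$ candidates arrive by time $u$, we make them helpers and are done. Otherwise let $H$ consist of the $(m+1)(m+2)$ of them that arrive last, and let $c$ be the first arrival in $H$. Let $S$ consist of $m+1$ active items with the largest loads in $u$. We make the jobs in $H$ helpers, let $Z$ be the set of active items outside $S$, and postpone jobs of $H\setminus S$ past $u$ via $Z$ as long as possible.

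The total load of $Z\cup(H\setminus S)$ in $u$ does not change, so it stays below $(m+1)p_j$. Hence at most $m$ jobs of $H\setminus S$ have all their work after slot $u$. So at least $(m+1)^2-m>Q$ of them have work in the slots $c,\dots,u$. By Lemma~\ref{lem:few}, at most $m$ items of $Z$ are pending in one of these slots. This slot is thin, since $|S|=m+1$. Every active candidate larger than $j^*$ arrives by time $c$, and $j^*$ arrives after time $u$.
\end{proof}

We apply Lemma~\ref{lem:far} once to each job that is far at the start of the round. Its conclusion is not affected by the later applications. Each time we also align the window of $j^*$, stopping at $t$ if the deadline would pass it. Before aligning we have $|I_{j^*}|\le2|I_j|$, where $I_j$ is the old window of $j$. So aligning adds at most $\min\{L,4|I_j|\}$, and afterwards $|I_{j^*}|\le6|I_j|$. It does not move the deadline beyond a point of $G$.

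\paragraph{Selected jobs.}
We divide $[s,b)$ into \emph{blocks} by cutting after each thin slot. Let $y$ be the end of the block that contains slot $b-L$. Let $U$ be one of the following sets: the set $Y$, the set of jobs released in one block before time $b-L$, or a set $J[b-a,\min\{b-a/2,y\})$ with $a\in\{1,2,4,\dots,L\}$. Within $U$, every far or excluded job is larger than all active jobs of the same weight. So if $n_w(U)$ jobs of weight $w$ in $U$ are not active, then the far and the excluded ones are among the $n_w(U)$ largest.

For each set $U$ of the first two types we apply~\eqref{eq:budget} with $v_w:=w\,n_w(U)$, and we \emph{select} the jobs in $\Top(U,\beta)$. For the sets of the third type we use a single budget vector. Let $v_w$ be the sum of $w\sqrt{a_j}$ over all their jobs $j$ of weight $w$ that are not active. We apply~\eqref{eq:budget} and select the jobs in $\Dyad(b,L,y,\beta)$. In this way every far or excluded job that arrives before $y$ is selected. We turn all selected active jobs into helpers.

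\begin{lem}\label{lem:mass}
Let $\mu$ be the sum of $w_j\sqrt{a_jL}$ over the far and the excluded jobs in all atoms, and let $P$ be the set of jobs that are selected or helpers. Then
\[
\sum_{j\in P}w_ja_j\le O(m^2)\,\mu\qquad\text{and}\qquad\sum_{j\in P}w_j\sqrt{a_j\min\{a_j,L/K\}}\le O(m^2)\,\frac{\log K}{\sqrt K}\,\mu .
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:far}, the sum of $w_j\sqrt{a_jL}$ over the jobs that were not active before the selection is $O(m^2)\mu$. By~\eqref{eq:budget} the same bound holds for the selected jobs in the first two atoms, where $a_j=L$. For all these jobs both claims follow, since $a_j\le L$.

The budget vector of $\Dyad(b,L,y,\beta)$ satisfies $\|\beta\|_1\sqrt L\le O(m^2)\mu$, and the jobs of this set with $a_j=a$ have total weight at most $\|\beta\|_1/\sqrt a$. It remains to note that, summing over $a=1,2,4,\dots,L$,
\[
\sum_a\sqrt a=O(\sqrt L)\qquad\text{and}\qquad\sum_a\sqrt{\min\{a,L/K\}}=O\bigl(\log K\cdot\sqrt{L/K}\bigr).\qedhere
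\]
\end{proof}

\subsection{Definition of the new subproblems}

As long as a far job, a helper, or a late reservation can be postponed past some slot via the set of all active items, we postpone it. This ends, since the work of these items only moves to the right. Afterwards let $b'$ be the first thin slot with $b'\ge b-L$. Then $b'<y\le b$. The next round will start at $b'$, which gives~\eqref{eq:start} for it.

We partition $[s,b')$ into \emph{pieces}. A piece is either a single thin slot or a \emph{run}, which is a maximal sequence of slots that are not thin. The pieces $[c,c')$ have the following properties.
\begin{itemize}
\item[(a)] Each piece lies in one block. If $b'>b-L$, then $[b-L,b')$ lies in the last piece, which is a run.
\item[(b)] In a run, at most $Q$ far jobs, helpers, and late reservations have work. This is Lemma~\ref{lem:few}.
\item[(c)] At most $M$ active items arrive before $c'$ and have work after slot $c'$. This holds because one of the slots $c'-1$ and $c'$ is thin.
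\end{itemize}
Note also that the window of a selected job in $X$ ends at $b$ or later. If the job arrives before $b-L$, then by property~\ref{s:aligned} its window ends in $G\cup\{t\}$.

We cut off the pieces from left to right using Lemma~\ref{lem:follow}. Let $[c,c')$ be the next piece, so that the current subproblem starts at $c$. Let $D$ be the set of selected jobs that arrive in this piece.
\begin{enumerate}
\item If the piece is a thin slot, we fix all jobs of $D\setminus E$ in the order of their indices. Their reservations are regular and are merged. If the piece is a run, we fix the at most $Q$ jobs of $D\setminus E$ that have work in it.
\item Consider the active items that arrive before $c'$, whose windows end after $c'$, and that have no work after slot $c'$. We shorten their windows so that they end at $c'+1$. For a job this lowers the deadline, and for a reservation it is an application of Split. Then we split all reservations at $c'$.
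\item We cut at $c'$. The set $X_1$ consists of the jobs in $X\setminus D$ that arrive before $c'$; each of them is active or a helper. The helpers form one group, and the jobs treated in step~2 form a second one. Every other job in $X_1$ with deadline after $c'$ forms a group by itself, and we regard its reservation as the same active item. On the right side we merge the reservations with window $[c',c'+1)$.
\item On the right side we fix, in the order of their indices, the remaining jobs of $D\setminus E$ that were released before $b-L$. Their reservations are regular and are merged. The jobs of $D\setminus E$ that are still left form the new set $Y$. By~(a) it is empty unless the piece is the last one.
\end{enumerate}
The excluded set is $D$ on the left side and $E\cap J[c',t)$ on the right side.

\begin{lem}
These steps respect the restrictions given by $\X$ and $\Gamma$. Each left side is structured of level $\ell-1$, and after the last piece the right side satisfies the invariant for the next round.
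\end{lem}

\begin{proof}
Every job set that occurs is built from the set $Y$ of this round, two sets $\Top(Y,\cdot)$, and $O(Q)$ basic sets. These are $B_1$ and $B_2$, the two sets that define $D\setminus Y$, at most $Q$ single jobs, and a few index intervals. There are $O(K)$ windows for regular reservations, so we always have $O(mK+m^2)$ reservations.

\emph{The right side.} A loose reservation has the window $[c',c'+1)$, or is an active item counted in~(c), or comes from a job fixed in step~1 that was released at $b-L$ or later. There are at most $m$, $M$, and $Q$ of these, and the third kind occurs only for the last piece. No late reservation is created. All windows are $\ell$-aligned or end at $t$, since windows of length $1$ and windows that end at $b$ are aligned. The new set $Y$ is obtained from $\Dyad(b,L,y,\beta)\cap J[b-L,b')$ by removing $B_1$, $B_2$, and at most $Q$ jobs. So $Y\in\Y$, and $E\cap Y=\emptyset=\Top(Y,0)$. The number of outlets and the remaining properties of $E$ are inherited.

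\emph{The left side.} Its length is at most $2L$, and by~(c) it has at most $M+2$ outlets. Property~\ref{s:aligned} is inherited. Its loose reservations were loose before step~1. Its late reservations come from late reservations or from jobs fixed in step~1 that have work in the piece. There are none if the piece is a single slot, and at most $Q$ by~(b) otherwise. Property~\ref{s:sets} follows from~(a) and the fact that $D$ contains all excluded jobs that arrive in the piece.

For property~\ref{s:top}, consider a cell of $G_i$ with $i<\ell-1$ that ends before $c'$. It ends by time $b-L_i$. Hence it lies before $b-L$ or within one of the intervals $[b-a,b-a/2)$. In both cases, among the jobs of one weight that are released in this cell and in the piece, the selected ones are the largest.
\end{proof}

\subsection{Bounding the cost}

\begin{proof}[Proof of Lemma~\ref{lem:decompose}]
It remains to prove the inequality. Call a job of $\Pi$ \emph{critical} if it is in $X$ and its original window has a boundary in its interior, or if it is excluded and arrives before some boundary. Let $\Xi$ be the part of $\Phi(\Pi)$ due to critical jobs. A critical job contributes $w_j\sqrt{|I_j|L}$ in the first case and $w_jL$ in the second.

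Each far job of a round descends from a critical job through the exchanges of Lemma~\ref{lem:far}, and different far jobs of the round descend from different critical jobs. A far job in the first two atoms is fixed in its round. Any other far job is fixed, or it lies in the first two atoms in the next round. So a critical job has far descendants in at most two rounds, and at the start of such a round the window is at most six times as long as the original one. Similarly, an excluded job lies in an atom in at most two rounds. A far job satisfies $a_j\le2|I_j|$. It follows that the values $\mu$ of all rounds sum to $O(\Xi)$.

\emph{Cost.} Turning a job $j$ into a helper, including the exchange in Lemma~\ref{lem:far}, increases the cost by at most $2w_ja_j$. Aligning costs at most $w_j\min\{L,4|I_j|\}\le2w_j\sqrt{|I_j|L}$ per far job. No other step increases the sum of the charges and the costs. By Lemma~\ref{lem:mass},
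\begin{equation}\label{eq:cost}
\text{total charge}+\sum_i\cost(\Pi_i)\le\cost(\Pi)+O(m^2)\,\Xi .
\end{equation}

\emph{Potential.} Each job lies in the job set of at most one $\Pi_i$. We distinguish four kinds of terms in $\sum_i\Phi(\Pi_i)$.
\begin{itemize}
\item A job that is excluded in a piece was selected in the round of this piece. It contributes at most $w_j\min\{L/K,2a_j\}\le2w_j\sqrt{a_j\min\{a_j,L/K\}}$.
\item Consider a job in the job set of some $\Pi_i$, and the last round at whose end it was far or a helper. Suppose that it was a helper. Then its window lies in $[b-2a_j,b)$. If the interior of the window contains a point of $G_{i'}$ with $i'<\ell-1$, then $L_{i'}\le\min\{2a_j,L/K\}$, because $b\in G_{i'}$. So the same bound holds.
\item Suppose that it was far. Since it was not fixed, its critical ancestor had a far descendant in only one round. So it contributes at most $\sqrt{6/K}$ times the share of this ancestor in $\Xi$. Similarly, a critical job that is excluded in $\Pi_k$ contributes at most $1/K$ times its share.
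\item All other terms belong to jobs that are not critical, and they are at most the corresponding terms of $\Phi(\Pi)$.
\end{itemize}
By Lemma~\ref{lem:mass} and the choice of $K$,
\[
\sum_i\Phi(\Pi_i)\le\Phi(\Pi)-\Xi+O(m^2)\frac{\log K}{\sqrt K}\,\Xi\le\Phi(\Pi)-\Xi/2 .
\]
Together with~\eqref{eq:cost} this proves the lemma for a suitable $A=O(m^2)$.
\end{proof}

\section{Hardness without migration}\label{sec:hard}

In this section we prove Theorem~\ref{thm:hard}. We reduce from the following problem, which we call \textsc{Row and Column Sums}. There are $k$ entries $e=1,\dots,k$. Each has a nonempty set $V_e\subseteq\{0,\dots,N\}$, a row $\row(e)$, and a column $\col(e)$. Rows and columns are numbered consecutively from $1$, and each contains an entry. We are given nonnegative integer targets $a_i$ for the rows and $b_g$ for the columns. The question is whether there are values $u_e\in V_e$ with these row and column sums. We prove the next lemma in Appendix~\ref{app:sums}.

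\begin{lem}\label{lem:sums}
If \textsc{Row and Column Sums} can be solved in time $\psi(k)N^{O(1)}$ for a computable function $\psi$, then $\mathrm{FPT}=\mathrm{W}[1]$.
\end{lem}

We may assume that $\sum_ia_i=\sum_gb_g=:S\le kN$. Let $S':=\sum_ii\,a_i+\sum_gg\,b_g\le2k^2N$, and define
\[
H_1:=2k^2N+1,\qquad H_2:=(kN+1)H_1,\qquad H_3:=(k+1)^{k+1}H_2,\qquad h_e:=H_3+(k+1)^{e-1}H_2 .
\]
For each entry $e$ and each $u\in V_e$ we create two \emph{value jobs} of size $h_e+H_1u+(\row(e)+\col(e))u$. They belong to the row and the column of $e$. Let $n_0$ be the number of value jobs, and let
\[
A_i:=\sum_{\row(e)\le i}h_e+H_1\sum_{i'\le i}a_{i'}+S',\qquad B_g:=\sum_{\col(e)\le g}h_e+H_1\sum_{g'\le g}b_{g'}+S' .
\]
For the last row and the last column these numbers have the same value $\Lambda$. A set of value jobs is \emph{good} if its total size is $\Lambda$, its size in the rows $1,\dots,i$ is at most $A_i$ for each $i$, and its size in the columns $1,\dots,g$ is at most $B_g$ for each $g$.

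\begin{lem}\label{lem:good}
There is a good set if and only if the answer to the instance is yes.
\end{lem}

\begin{proof}
A solution $(u_e)_e$ directly gives a good set. Conversely, all sizes lie in $[H_3,(1+1/k)H_3)$ and $\Lambda\in[kH_3,(k+1)H_3)$, so a good set has exactly $k$ jobs. Comparing digits shows that it has one job for each entry, and that its values satisfy $\sum_eu_e=S$ and $\sum_e(\row(e)+\col(e))u_e=S'$. Since $S'<H_1$, the values in the rows $1,\dots,i$ sum to at most $a_1+\dots+a_i$. By partial summation $\sum_e\row(e)u_e\ge\sum_ii\,a_i$, with equality only if all row sums meet their targets. The same holds for the columns. By the definition of $S'$, both inequalities are tight.
\end{proof}

\paragraph{The scheduling instance.}
There are two machines of speed $1$. Suppose that we have a $C$-approximation algorithm with $C\in\N$, and let $R:=C(k+5)+2$. Let $t_0:=0$, and let $t_g$ be the total size of the columns $1,\dots,g$ minus $B_g$. These numbers increase, because we created each job twice. The jobs of column $g$ are released at time $t_{g-1}$. Let $T_0$ be the last of the numbers $t_g$.

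Time consists of alternating \emph{open} and \emph{closed} periods. Open period $0$ is $[0,T_0+1)$. For each row $i$ there is an open period $i$ of length $A_i-A_{i-1}$, where $A_0:=0$. If open period $i$ ends at time $\tau_i$, then the following closed period ends at time $R\tau_i$ for $i\ge1$, and at time $Rn_0\tau_0$ for $i=0$. Let $T^*$ be the end of the last closed period.

We add a job $j_0$ of size $T_0+1$ released at time $0$, and a job $j_1$ of size $\Lambda+1$ released at time $T_0$. These two jobs and the value jobs are the \emph{main} jobs. The \emph{class} of a value job is its row, the class of $j_0$ is $0$, and the class of $j_1$ is the last row. A job of class $i$ has weight $1/\tau_i$. Finally, we fill the closed periods with streams of tiny jobs, a device that goes back to~\cite{KTW99}. Let $\theta:=1/(8RT^*(k+1)^2)$. At each multiple of $\theta$ in a closed period we release two jobs of size $\theta$ and weight $1/T^*$. The size of the instance is $\psi(k)N^{O(1)}$ for a computable $\psi$.

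A schedule of the main jobs without migration is \emph{clean} if it uses only open periods and finishes each job of class $i$ by time $\tau_i$.

\begin{lem}\label{lem:clean}
There is a clean schedule if and only if there is a good set. In this case the whole instance has a schedule without migration of cost at most $k+5$.
\end{lem}

\begin{proof}
The total size of the main jobs is twice the open time, so a clean schedule is never idle in an open period. It runs $j_0$ throughout $[0,T_0+1)$, and $j_1$ throughout the open time from $T_0$ on. So these jobs are on different machines. The value jobs on the machine of $j_0$ fill exactly the open periods $1,2,\dots$, and the others fill exactly $[0,T_0)$. The former jobs form a good set: the deadlines give the bounds $A_i$, and the absence of idle time before $t_g$ gives the bounds $B_g$.

Conversely, given a good set, we run it after $j_0$ in the order of the rows. We run the other value jobs before $j_1$ in the order of the columns, which fills $[0,T_0)$. We run each tiny job upon its release. The good set costs at most $k$, the other value jobs at most $n_0T_0/\tau_1\le1$, the jobs $j_0,j_1$ at most $2$, and the tiny jobs at most $2$.
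\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We show that a schedule without migration of cost less than $R-1$ yields a clean schedule. Since $C(k+5)<R-1$, the approximation algorithm then decides the given instance by Lemmas~\ref{lem:good} and~\ref{lem:clean}, and Lemma~\ref{lem:sums} applies.

In such a schedule each job of class $i$ finishes before time $R\tau_i$, so it uses no open period after period $i$. Suppose that the main jobs receive at least $x:=1/(k+1)$ units of work in some closed period. Then at its end the tiny jobs have at least $x$ units of unfinished work. During the next $x/4$ time units at least $x/(2\theta)$ of them are unfinished, which costs $x^2/(8\theta T^*)=R$. This is impossible. There are at most $k+1$ closed periods, so in total the main jobs receive less than one unit of work in them.

Now delete the closed periods from the time axis and keep the assignment of the main jobs to the machines. Consider a machine and an interval with integer endpoints. The jobs on this machine whose windows $[r_j,\tau_i)$ lie in the interval exceed its length by less than $1$. Since sizes are integers, they do not exceed it at all. Hence the earliest-deadline-first rule on each machine gives a clean schedule.
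\end{proof}

\appendix

\section{Omitted proofs}

\subsection{Bounding release times and weights}\label{app:bounded}

Consider an instance with integer release times whose speeds and sizes are integers of value $n^{O_\epsilon(1)}$. We look for integer deadlines. We may restrict them to be at most $T$. Indeed, if integral amounts as in Theorem~\ref{thm:flow} include work after time $T$, then one of the $p(J)$ slots in $[\max_jr_j,T)$ is empty, and we can move a unit of this work there.

We split the instance whenever two consecutive release times differ by at least $p(J)$. The time horizons of the parts are disjoint, so the parts can be solved independently. After shifting its first release time to $0$, each part has $T\le n\,p(J)$.

In each part we raise all weights to at least $\epsilon\max_jw_j/(nT)$. This adds at most $\epsilon\max_jw_j\le\epsilon\OPT$ to the cost. We then scale the smallest weight to $1$ and round all weights up to powers of $1+\epsilon$. The result is a bounded instance, and we have lost a factor $1+O(\epsilon)$.

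\subsection{Proof of Lemma~\ref{lem:sums}}\label{app:sums}

It is $\mathrm{W}[1]$-hard to decide whether a graph has a clique of size $q\ge2$, with parameter $q$~\cite{DF95}. Let the vertices be $1,\dots,\nu$, and assume that there is an edge. We encode them by a non-averaging set, an idea used for example in~\cite{JKMS13}. Let $\gamma(v):=v+(q\nu+1)v^2$ and $N:=q\,\gamma(\nu)$. A sum of at most $q$ codes determines both the sum of the vertices and the sum of their squares.

We create a column for each $i\in\{1,\dots,q\}$ and a row for each pair $\{i,i'\}$, all with target $N$. For each ordered pair $(i,i')$ with $i\ne i'$ there is an entry in column $i$ and row $\{i,i'\}$ whose values are the codes $\gamma(v)$. Each column gets one further entry with the values $N-(q-1)\gamma(v)$. These entries form an additional row. Each row $\{i,i'\}$ gets one further entry with the values $N-\gamma(v)-\gamma(v')$ for the edges $\{v,v'\}$. These entries form an additional column. We try all targets for the additional row and column, of which there are polynomially many. There are $k=O(q^2)$ entries.

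A clique gives a solution for some choice of these two targets. Conversely, consider a solution in which entry $(i,i')$ has the value $\gamma(v_{ii'})$ and the further entry of column $i$ corresponds to $v_i$. Column $i$ gives $\sum_{i'}v_{ii'}=(q-1)v_i$ and $\sum_{i'}v_{ii'}^2=(q-1)v_i^2$. Hence $\sum_{i'}(v_{ii'}-v_i)^2=0$, so $v_{ii'}=v_i$ for all $i'$. Row $\{i,i'\}$ then shows that $v_i,v_{i'}$ have the same sum and the same sum of squares as the ends of some edge. So $\{v_i,v_{i'}\}$ is this edge, and $v_1,\dots,v_q$ form a clique.\qed

\end{document}
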